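\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\tO}{\widetilde{O}}

\title{Computing Maximum Flow with Sampled Cut Dictionaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that finds a maximum $s$-$t$ flow and a minimum $s$-$t$ cut in a directed graph with $m$ arcs and integer capacities at most $U$ in expected time $O(m\log^{4+o(1)}m\cdot\log(mU))$. For polynomially bounded data this is $O(m\log^{5+o(1)}m)$, and the latter bound also holds for minimum-cost flow. This improves on the $\tO(m^{10/7}U^{1/7})$ bound of M\k{a}dry \cite{Madry16}. It also improves on the fastest previous algorithm, the near-linear time algorithm of Wice \cite{Wice26}, whose polylogarithmic overhead has a large and unspecified exponent. We obtain the same improvement for bipartite $b$-matching.

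The algorithm has two parts. The first is a short primal dual process that updates the flow on one random arc at a time and halves the duality gap using a dictionary of cuts. The second samples such a dictionary in $O(m\log^4m)$ time, no matter how slow the near-linear time congestion approximator that it calls is.
\end{abstract}

\section{Introduction}

Few problems have shaped the design of graph algorithms as much as the maximum $s$-$t$ flow problem and the minimum $s$-$t$ cut problem. They form the standard example of combinatorial duality, and their running time enters that of many other algorithms. Below, $n$ is the number of vertices, $m$ the number of arcs and $U$ the largest integer capacity. The notation $\tO(\cdot)$ hides polylogarithmic factors.

The $\tO(m\min\{m^{1/2},n^{2/3}\}\log U)$ bound of Goldberg and Rao \cite{GR98} stood until continuous methods were brought to the problem \cite{Madry13,LS14}. M\k{a}dry \cite{Madry16} obtained a running time of $\tO(m^{10/7}U^{1/7})$ by augmenting along electrical flows. For polynomially bounded $U$, later work gave the bounds $m^{4/3+o(1)}U^{1/3}$ \cite{KLS20}, $\tO(m+n^{3/2})$ \cite{BLL21} and $m^{1+o(1)}$ \cite{CKL22}. The almost-linear bound was subsequently sharpened and simplified \cite{BCK24,LW26}.

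Very recently, Wice \cite{Wice26} reached an expected running time of $O(m\log^{O(1)}(nU))$. The exponent is not stated there, and it is large. That algorithm makes $O(\log^2(nU))$ calls to a refinement routine. Each call builds logarithmically many congestion approximators of the whole graph, and then optimizes a function whose curvature bound is at least of order $\log^{24}(nU)$.

Congestion approximators come from the study of approximate flows in undirected graphs \cite{Sherman13,KLOS14,RST14,Peng16}. Their quality has since been improved to $O(\log^2n\log\log n)$ \cite{ADK25,HMR26}, and their construction has been simplified \cite{LRW25,FLL26}. Building one is still expensive. For instance, the first near-linear time algorithm for approximate undirected flow \cite{Peng16} carries about forty logarithmic factors.

A separate line of work seeks running times that do not depend on $U$ at all; see Orlin \cite{Orlin13}. We do not address that question.

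\paragraph{Bipartite Matching Problem.}
In the bipartite $b$-matching problem each vertex $v$ may be used $b_v\le B$ times, and the goal is to select as many edges as possible. This is a maximum flow problem with $U=B$. After the $O(m\sqrt n)$ bound of Hopcroft and Karp \cite{HK73} for $B=1$, its history on sparse graphs has followed that of maximum flow, and the best previous bound is again that of \cite{Wice26}.

\subsection{Our Contribution}

\begin{theorem}\label{thm:maxflow}
A maximum $s$-$t$ flow and a minimum $s$-$t$ cut in a directed graph with $m$ arcs and integer capacities at most $U$ can be computed by a Las Vegas algorithm in expected time
\[
O\big(m\log^{4+o(1)}m\cdot\log(mU)\big).
\]
The same bound, with $B$ in place of $U$, holds for bipartite $b$-matching.
\end{theorem}

We derive this by capacity scaling from the following statement.

\begin{theorem}\label{thm:mincost}
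A minimum-cost circulation in a directed graph with $m$ arcs, whose capacities and costs are integers of magnitude $m^{O(1)}$, can be computed by a Las Vegas algorithm in expected time $O(m\log^{5+o(1)}m)$.
\end{theorem}

To our knowledge, this exponent is smaller than any previously known even for approximating the maximum flow of a general undirected graph within a constant factor.

Our starting point is the insight of Wice \cite{Wice26} that cuts make good coordinates for vertex potentials. If arcs are weighted by their inverse slacks, then the move to a slightly shrunken target has small $\ell_1$-norm in the cuts of a static congestion approximator. We take this idea from \cite{Wice26}, together with the use of a piecewise linear exponential. We add two ingredients.

The first is a different way to carry out the move. We let flows and cut coefficients both evolve multiplicatively. Each step updates the flow on one random arc and gives the cuts crossing that arc an extra push. This push is the extrapolation step of stochastic primal dual methods \cite{ZX17,CERS18}, and the analysis uses local norms, as in \cite{CJST20}. Sampling arcs at rates that depend on the current state makes all the error terms cancel. The process works with a constant margin and constant accuracy, and its guarantees hold in expectation. As a result, $O(\log m)$ phases suffice, and none has to be repeated to boost its probability of success.

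The second ingredient removes the cost of the congestion approximator. A phase needs to represent only one vector, which is unknown but fixed, so a random family of cuts is enough. We show how to shrink the graph by any polylogarithmic factor while losing only a factor of $\log^{o(1)}m$ in expectation. The congestion approximator is then built on a graph so small that its running time does not matter. The reduction follows the multiplicative weights scheme of R\"acke \cite{Racke08} and M\k{a}dry \cite{Madry10}. In place of low-stretch trees it uses the ball growing of Alon, Karp, Peleg and West \cite{AKPW95}, stopped as soon as a ball has polylogarithmic volume. Jambulapati and Sidford \cite{JS21} earlier used mild size reductions to avoid logarithmic losses in Laplacian solvers.

Of the five logarithms in Theorem~\ref{thm:mincost}, two are the quality of the congestion approximator and one is its depth. One is the duration of a phase, and one is the number of phases. We do not reach linear time, and we have no reason to think that five is optimal.

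\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects definitions and the results on cuts that we cite. Section~\ref{sec:basic} presents the primal dual framework, with a running time that depends on the cost of building a dictionary. Section~\ref{sec:improved} gives the fast construction of a dictionary and proves both theorems. Routine proofs appear in the appendix.

\section{Preliminaries}\label{sec:prelim}

We charge unit time for an arithmetic operation, a comparison, the rounding of a number, and the drawing of a uniform number from $[0,1]$. Arithmetic is treated as exact; Appendix~\ref{app:precision} discusses finite precision. We assume that $m$ exceeds a suitable constant. Hidden constants may depend on the exponents in bounds of the form $m^{O(1)}$.

\paragraph{Transshipment Problem.}
An instance consists of a directed graph $(V,E)$, arc costs $c$, and demands $b\in\R^V$ that sum to zero. A flow $f\ge0$ is \emph{feasible} if its net inflow at each vertex $v$ is $b_v$, and we want to minimize $c^Tf$. Potentials $y\in\R^V$ give the arc $e=(u,v)$ the \emph{slack}
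\[
s_e(y):=c_e-(y_v-y_u).
\]
The dual problem is to maximize $b^Ty$ subject to $s(y)\ge0$. Every feasible $f$ and every $y$ satisfy $f^Ts(y)=c^Tf-b^Ty$. For an optimal flow $f^*$ we write
\[
\gap(y):=c^Tf^*-b^Ty=\sum_e f^*_es_e(y).
\]

The next lemma combines standard reductions with the random cost perturbation of \cite{DS08}. It is proved in Appendix~\ref{app:prep}.

\begin{lemma}\label{lem:prep}
From an instance of Theorem~\ref{thm:mincost} one can construct, in linear time, a random transshipment instance of linear size, a feasible flow $f^0\ge\frac12$, and potentials $y^0$ with $1\le s(y^0)\le m^{O(1)}$. The underlying graph is connected, the data are integers of magnitude $m^{O(1)}$, and:
\begin{enumerate}
\item[(a)] every integral optimal flow yields a minimum-cost circulation;
\item[(b)] with probability at least $\frac12$, the optimal flow $f^*$ is unique, integral and supported on a forest, and there are optimal potentials $y^*$ whose slacks $s^*$ satisfy $s^*\le s(y^0)$ and $s^*_e\ge1/|V|$ whenever $f^*_e=0$.
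\end{enumerate}
\end{lemma}

\paragraph{Cut Dictionaries.}
Consider a connected undirected graph with positive edge weights $w$. Let $\partial S$ be the set of edges with exactly one endpoint in $S$. A \emph{dictionary} is a family $\cS$ of vertex sets, and its \emph{depth} is the largest number of sets containing one vertex. It is stored by listing the sets that contain each vertex. For $y\in\R^V$ define
\[
\|y\|_w:=\sum_{e=uv}w_e|y_u-y_v|,\qquad
\|y\|_{\cS}:=\min\Big\{\sum_{S\in\cS}w(\partial S)|z_S|\ :\ y-\sum_{S\in\cS}z_S\one_S\text{ is constant}\Big\}.
\]

A \emph{dictionary routine of quality $q$ and time $\cT$} is a randomized procedure that takes such a graph, with $m$ edges and weights within a factor $m^{O(1)}$ of each other. It \emph{succeeds} with probability $1-O(1/m)$, and success need not be detectable. When it succeeds, it returns within time $\cT$ a dictionary of $O(m)$ sets and depth $O(\log m)$. Moreover, for every fixed $y$,
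\begin{equation}\label{eq:quality}
\E\big[\one_{\rm success}\,\|y\|_{\cS}\big]\le q\,\|y\|_w .
\end{equation}
We always have $1\le q\le\log^{O(1)}m$.

\paragraph{Sparsifiers and Congestion Approximators.}
We use the following two results. Both concern connected graphs with $n$ vertices, $m$ edges and polynomially bounded integer weights, and both hold with high probability.

\begin{theorem}[\cite{BK15}]\label{thm:bk}
In $O(m\log^3n)$ time one can compute a reweighted subgraph with $O(n\log n)$ edges and polynomially bounded weights in which every cut has between $\frac12$ and $\frac32$ times its original weight.
\end{theorem}

\begin{theorem}[\cite{ADK25,HMR26}]\label{thm:ca}
For some constant $C$, in $O(m\log^Cm)$ time one can compute a laminar family $\cS$ of depth $O(\log n)$ with the following property. Every demand vector $b'$ that sums to zero and has $|b'(S)|\le w(\partial S)$ for all $S\in\cS$ can be routed by a flow $f$ with $|f_e|\le q_0w_e$ on each edge, where $q_0=O(\log^2n\log\log n)$.
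\end{theorem}

By linear programming duality, $\|y\|_\cS$ is the maximum of $y^Tb'$ over these demand vectors. Routing $b'$ shows that $y^Tb'\le q_0\|y\|_w$. Hence the family of Theorem~\ref{thm:ca} satisfies $\|y\|_\cS\le q_0\|y\|_w$ for all $y$. Likewise, since $\|y\|_w$ is the integral of the weights of the threshold cuts of $y$, Theorem~\ref{thm:bk} preserves $\|y\|_w$ for all $y$ within the same factors as it preserves cuts.

\section{Improving Potentials with a Cut Dictionary}\label{sec:basic}

In this section we prove the following reduction.

\begin{theorem}\label{thm:reduction}
Given a dictionary routine of quality $q$ and time $\cT$, the problem of Theorem~\ref{thm:mincost} can be solved by a Las Vegas algorithm in expected time $O\big((\cT+qm\log^2m\log\log m)\log m\big)$.
\end{theorem}

We work on the instance of Lemma~\ref{lem:prep}, and $m$ now denotes its number of arcs. For the analysis we assume that (b) holds and fix $f^*$, $y^*$ and $s^*$. The algorithm does not know them.

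\subsection{Primal Dual Coupling}

A \emph{state} is a pair $(y,\mu)$, where $s:=s(y)>0$ and $\mu>0$ is a scale. We compare it with the optimum through the nonnegative vectors
\[
\phi_e:=\frac{f^*_es_e}{\mu},\qquad \psi_e:=\frac{s^*_e}{s_e},
\]
and the quantity
\[
X(y,\mu):=\|\phi\|_1+\frac{\|\psi\|_1}{384}.
\]
Here $\|\phi\|_1=\gap(y)/\mu$, and $\|\psi\|_1$ measures how much the slacks still have to grow. Complementary slackness gives $\phi^T\psi=0$. We call the state \emph{regular} if $X\le m^2/384$, so that both norms are at most $m^2$.

The algorithm proceeds in \emph{phases}. Each phase halves $\mu$ and keeps $X$ of order $m$ in expectation.

\begin{lemma}\label{lem:phase}
Let $(y,\mu)$ be a regular state whose slacks are within a factor $m^{O(1)}$ of each other, and let $X=X(y,\mu)$. There is an event $\cE$ of probability $1-O(1/m)$ on which a phase returns potentials $y'$ with $s(y')\ge s/128$. Furthermore,
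\begin{align*}
\E[\one_\cE\,X(y',\mu/2)]&\le \tfrac12X+513m,\\
\E[\one_\cE\cdot\text{\rm time}]&=O\big(\cT+q(m+X)\log^2m\log\log m\big).
\end{align*}
\end{lemma}

\paragraph{Coordinates.}
A phase starts by running the dictionary routine on the underlying undirected graph with weights $w_e:=1/s_e$. Each set $S$ of the dictionary, other than $\emptyset$ and $V$, gives the two vectors $\pm\one_S/w(\partial S)$. Call all these vectors $a_1,\dots,a_D$, where $D=O(m)$. For $e=(u,v)$ let
\[
M_{ei}:=w_e\big(a_i(v)-a_i(u)\big),\qquad g_i:=\frac{b^Ta_i}{\mu}.
\]
Each column of $M$ has $\ell_1$-norm $1$, and each row has at most $d=O(\log m)$ nonzero entries. As $f^*$ is feasible, we have $g=M^T\phi$. Therefore
\begin{equation}\label{eq:xi}
\Xi:=\max\{\|g\|_\infty,\ \|g\|_1/d\}\le\|\phi\|_1 .
\end{equation}

A vector $z\in\R^D$ describes the potentials $y(z):=y+\sum_iz_ia_i$. Their slacks are $s_e\varsigma_e(z)$ and their gap is $\mu\Gamma(z)$, where
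\[
\varsigma(z):=\one-Mz,\qquad \Gamma(z):=\phi^T\varsigma(z).
\]

Put $\sigma:=1/32$. Let $z^*\ge0$ be a cheapest representation of $(1-\sigma)(y^*-y)$ in the dictionary, and let $R:=\|z^*\|_1$. We have $\|y^*-y\|_w=\sum_e|1-\psi_e|\le m+\|\psi\|_1$. By \eqref{eq:quality},
\begin{equation}\label{eq:target}
\varsigma^*:=\varsigma(z^*)=\sigma\one+(1-\sigma)\psi,\qquad
\E[\one_{\rm success}R]\le q(m+\|\psi\|_1).
\end{equation}

\subsection{Progress Steps}\label{sec:steps}

Let $\xi:\R\to\R$ be zero on $(-\infty,0]$, equal to $2^j-1$ at each integer $j\ge0$, and linear between consecutive integers. Define
\[
\Psi(\omega):=\int_0^\omega\xi,\qquad \hat\xi(\omega):=2^{1+\max\{0,\lfloor\omega\rfloor\}} .
\]
The following elementary bounds are checked in Appendix~\ref{app:fact}.

\begin{fact}\label{fa:xi}
For all $\omega\in\R$, $|x|\le1$ and $a\ge0$:
\begin{enumerate}
\item[(a)] $1+\xi(\omega)\le\hat\xi(\omega)\le2+2\xi(\omega)\le4+4\Psi(\omega)$;
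\item[(b)] $\hat\xi(\omega+x)\le2\hat\xi(\omega)$ and $\Psi(\omega+x)\le\Psi(\omega)+\xi(\omega)x+\frac12\hat\xi(\omega)x^2$;
\item[(c)] $\frac12\Psi(\omega)-a\omega\ge-a\,(1+\log_2(1+2a))$.
\end{enumerate}
\end{fact}

Set $\eta:=2^{15}q$ and $T:=1280\ln m$. A phase maintains a vector $f\in\R^E_{>0}$, a vector $\omega\in\R^D$ and a clock $t$. One can think of $f_e$ as a flow measured in units of $\mu/s_e$. Initially $f=\one$, $\omega=0$ and $t=0$. As long as $t<T$, we compute
\[
\Lambda:=\eta\|f\|_1+128m+8\sum_i\hat\xi(\omega_i)+\eta\,\Xi .
\]
If $\Lambda>m^7$ we abort. Otherwise we let $h$ be the power of two with $\frac1{4\Lambda}<h\le\frac1{2\Lambda}$, add $h$ to the clock, and perform a \emph{progress step}. It consists of the following two parts.

\paragraph{Dual Step.}
Set
\[
\omega\leftarrow\omega+hv,\qquad\text{where }v:=\eta\,(g-M^Tf)-\one .
\]
With the new value of $\omega$, let $z_i:=\xi(\omega_i)$ and $\hat z_i:=\hat\xi(\omega_i)$. Thus the coefficient of a cut grows when the flow fails to meet the demand across that cut. The definition of $\Lambda$ gives
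\begin{equation}\label{eq:speed}
\|v\|_\infty\le\Lambda,\qquad \|v\|_1\le d\Lambda .
\end{equation}

\paragraph{Primal Step.}
Each arc has a target $\tau_e$ for its relative slack. It is $\tau_e:=16$ if $f_e\le1$, and $\tau_e:=\sigma/2$ if $f_e>1$. Define
\[
p_e:=\tau_e-\varsigma_e(z),\qquad
\rho_e:=\eta f_e+128+8\sum_i|M_{ei}|\hat z_i,\qquad
\delta_e:=\frac{p_e}{\rho_e},\qquad
\Delta_e:=\frac{f_e\delta_e}{1-\delta_e}.
\]
Choose at most one arc, picking $e$ with probability $h\rho_e$. If $e$ is picked, set
\begin{equation}\label{eq:update}
f_e\leftarrow f_e+\Delta_e=\frac{f_e}{1-\delta_e},\qquad
\omega_i\leftarrow\omega_i-\frac{2\eta M_{ei}\Delta_e}{\rho_e}\quad\text{for all }i .
\end{equation}

The probabilities are well defined. By \eqref{eq:speed} and Fact~\ref{fa:xi}(b), the dual step at most doubles each $\hat\xi(\omega_i)$, so $\sum_e\rho_e\le2\Lambda$. Also, $|p_e|\le16+\sum_i|M_{ei}|\hat z_i$. Hence $|\delta_e|\le\frac18$ and $|\Delta_e|\le f_e/7$.

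\paragraph{Output.}
A sum $\sum h(\cdot)$ will always run over the progress steps of the phase, with $z$, $\tau$, $p$ and $f$ taken at the start of the primal step. A bar denotes the average $\frac1t\sum h(\cdot)$ at the final value of the clock. The phase returns $y':=y(\bar z)$, unless some $\varsigma_e(\bar z)<\sigma/4$, in which case it aborts.

\medskip
A step changes all of $\omega$, but it can be carried out lazily. The next lemma is proved in Appendix~\ref{app:impl}.

\begin{lemma}\label{lem:impl}
Given the dictionary, a phase with $N$ progress steps takes $O((m+N)\log m\log\log m)$ expected time.
\end{lemma}

We measure progress with the two potential functions
\[
\Phi_0:=\|f\|_1+\frac1\eta\sum_i\big(\Psi(\omega_i)-z^*_i\omega_i\big),\qquad
\Phi_1:=\Phi_0-\sum_e\phi_e\ln f_e .
\]
Their changes are bounded in terms of
\[
Q:=32m+\sigma\|\phi\|_1+\frac R\eta,\qquad
\cD:=\frac14\sum_ef_e(\sigma+\psi_e)+\frac{\|z\|_1}{\eta}.
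\]
The number $Q$ is fixed during the phase, while $\cD\ge0$ changes from step to step.

\begin{lemma}\label{lem:drift}
Given the history before a progress step, that step increases $\Phi_0$ by at most $h(Q-\cD-\Gamma(z))$ in expectation, and it increases $\Phi_1$ by at most $h(Q-\cD)$ in expectation.
\end{lemma}

\begin{proof}
Let $\zeta:=M(z-z^*)=p+\varsigma^*-\tau$. Since $g=M^T\phi$ and $\phi^T\psi=0$, we have
\[
g^T(z-z^*)=\phi^T(\varsigma^*-\varsigma(z))=\sigma\|\phi\|_1-\Gamma(z).
\]
By convexity, the dual step increases $\Psi(\omega_i)$ by at most $hv_iz_i$; here we use that $z_i$ is the derivative at the new point. So it increases $\Phi_0$ by at most
\begin{equation}\label{eq:dualstep}
\frac h\eta(z-z^*)^Tv=h\Big(\sigma\|\phi\|_1-\Gamma(z)+\frac{R-\|z\|_1}{\eta}-\sum_ef_e\zeta_e\Big).
\end{equation}

Suppose that the primal step picks $e$. Write $f'_e:=f_e+\Delta_e$, so that $\Delta_e=f'_ep_e/\rho_e$. As $\rho_e\ge\eta f_e$, the update \eqref{eq:update} moves each $\omega_i$ by at most $2/7$. By Fact~\ref{fa:xi}(b), it increases $\Phi_0$ by at most
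\[
\Delta_e-\frac{2\Delta_e\zeta_e}{\rho_e}+\frac{2\eta\Delta_e^2}{\rho_e^2}\sum_iM_{ei}^2\hat z_i .
\]
We have $\sum_iM_{ei}^2\hat z_i\le\rho_e/8$ and $f'_e\le\frac87f_e$. Hence the last term is at most
\[
\frac{\eta\Delta_e^2}{4\rho_e}\le\frac{\Delta_e^2}{f'_e}=\frac{\Delta_ep_e}{\rho_e}.
\]
Multiply by the probability $h\rho_e$, and add the term $-hf_e\zeta_e$ from \eqref{eq:dualstep}. The total contribution of the arc $e$ is at most
\[
h\big(f'_ep_e-2\Delta_e\zeta_e+\Delta_ep_e-f_e\zeta_e\big)
=h(f_e+2\Delta_e)(p_e-\zeta_e)
=h(f_e+2\Delta_e)(\tau_e-\varsigma^*_e).
\]
The current dual point has cancelled out. Now $f_e/2\le f_e+2\Delta_e\le2f_e$. If $f_e>1$, then $\varsigma^*_e-\tau_e\ge(\sigma+\psi_e)/2$. If $f_e\le1$, then $(f_e+2\Delta_e)\tau_e\le32$ and $\varsigma^*_e\ge(\sigma+\psi_e)/2$. In both cases the contribution is at most $h(32-\frac14f_e(\sigma+\psi_e))$. Summing over the arcs proves the claim about $\Phi_0$.

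Finally, picking $e$ increases $\ln f_e$ by $-\ln(1-\delta_e)\ge\delta_e$. So the expected increase of $-\sum_e\phi_e\ln f_e$ is at most
\[
-h\,\phi^Tp=h\big(\Gamma(z)-\phi^T\tau\big)\le h\,\Gamma(z).
\]
This gives the claim about $\Phi_1$.
\end{proof}

\subsection{Analysis of the Algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
By \eqref{eq:target} and Markov's inequality, with probability $1-O(1/m)$ the dictionary routine succeeds and $R\le m^4$. Until the last paragraph of the proof we condition on such a dictionary. In particular $Q\le m^4$.

Because of the test $\Lambda\le m^7$, the number of steps is bounded. We may therefore sum the bounds of Lemma~\ref{lem:drift} up to the moment when the phase stops or aborts. At that moment $t\le T+1$.

\medskip\noindent\emph{Summing the potentials.}
Initially $\Phi_0=\Phi_1=m$. We have $\frac12f_e-\phi_e\ln f_e\ge-\phi_e\ln(2m^2)$, since $\phi_e\le m^2$. Apply also Fact~\ref{fa:xi}(c) with $a=z_i^*\le m^4$. As $7(\|\phi\|_1+R/\eta)\ln m\le TQ$, both potentials are always at least
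\[
\frac12\|f\|_1+\frac1{2\eta}\sum_i\Psi(\omega_i)-TQ .
\]
Since $m+(T+1)Q+TQ\le3TQ$, the final values of $f$ and $\omega$ satisfy
\begin{equation}\label{eq:sum}
\E\Big[\frac12\|f\|_1+\frac1{2\eta}\sum_i\Psi(\omega_i)+\sum h\cD\Big]\le3TQ,
\qquad
\E\Big[\sum h\,\Gamma(z)\Big]\le3TQ .
\end{equation}
By \eqref{eq:xi} and Fact~\ref{fa:xi}(a), the final value of $\Lambda$ has expectation $O(\eta TQ)\le m^5$. So the test $\Lambda>m^7$ aborts the phase with probability at most $m^{-2}$.

\medskip\noindent\emph{Feasibility.}
Let $P_e:=\sum hp_e$. One step multiplies $e^{P_e}/f_e$, in expectation, by
\[
e^{hp_e}(1-h\rho_e\delta_e)=e^{hp_e}(1-hp_e)\le1 .
\]
Hence $\E[e^{P_e}/f_e]\le1$ at the end. By \eqref{eq:sum}, the final $f_e$ has expectation at most $m^5$. The Cauchy--Schwarz inequality now gives $\E[e^{P_e/2}]\le m^{5/2}$. By Markov's and Jensen's inequalities,
\begin{equation}\label{eq:P}
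\Pr[P_e>10\ln m]\le m^{-5/2},\qquad \E[\max\{P_e,0\}]\le2\ln(1+m^{5/2})\le6\ln m .
\end{equation}

Let $\cE$ be the event that the dictionary is as assumed, the clock reaches $T$, and $P_e\le10\ln m=\sigma T/4$ for all arcs. It has probability $1-O(1/m)$. On $\cE$ we have
\begin{equation}\label{eq:newslack}
\varsigma_e(\bar z)=\bar\tau_e-P_e/t\ge\bar\tau_e-\sigma/4\ge\sigma/4=1/128 .
\end{equation}
So the phase returns $y'$, and $s(y')\ge s/128$. Let $\phi'$ and $\psi'$ be the vectors of the state $(y',\mu/2)$.

\medskip\noindent\emph{The new slacks.}
Suppose that $\cE$ holds. If $\bar f_e\le\frac12$, then $f_e\le1$ for at least half of the time. In that case $\bar\tau_e\ge8$, and \eqref{eq:newslack} gives $\varsigma_e(\bar z)\ge4$. If $\bar f_e>\frac12$, then $1/\varsigma_e(\bar z)\le128\le256\bar f_e$. Since $\psi'_e=\psi_e/\varsigma_e(\bar z)$, we obtain
\[
\|\psi'\|_1\le\frac14\|\psi\|_1+256\,\psi^T\bar f\le\frac14\|\psi\|_1+\frac{1024}{T}\sum h\cD .
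\]
By \eqref{eq:sum}, $\E[\one_\cE\|\psi'\|_1]\le\frac14\|\psi\|_1+3072Q$.

\medskip\noindent\emph{The new gap.}
We have $\sum h\,\Gamma(z)=\phi^T\sum h\tau-\phi^TP\ge-\phi^TP$. By \eqref{eq:P}, the negative part of this sum has expectation at most $6\|\phi\|_1\ln m\le TQ$. By \eqref{eq:sum}, its positive part therefore has expectation at most $4TQ$. On $\cE$ we have $\|\phi'\|_1=2\Gamma(\bar z)=\frac2t\sum h\,\Gamma(z)$ with $t\ge T$. Hence $\E[\one_\cE\|\phi'\|_1]\le8Q$.

\medskip\noindent\emph{The number of steps.}
The number of steps is at most $\sum h\cdot4\Lambda$. By \eqref{eq:xi}, \eqref{eq:speed} and Fact~\ref{fa:xi},
\[
\Lambda=O\big(m+\eta\|\phi\|_1+\eta\|f\|_1+\|z\|_1\big)=O\big(\eta(Q+\cD)\big).
\]
So by \eqref{eq:sum} the expected number of steps is $O(\eta TQ)$.

\medskip
It remains to average over the dictionary. By \eqref{eq:target} and the choice of $\eta$,
\[
\E[\one_{\rm success}\,Q]\le32m+\frac{\|\phi\|_1}{32}+\frac{m+\|\psi\|_1}{2^{15}} .
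\]
Consequently
\[
\E[\one_\cE X(y',\mu/2)]\le\frac{\|\psi\|_1}{1536}+16\,\E[\one_{\rm success}Q]
\le513m+\frac{\|\phi\|_1}{2}+\frac{\|\psi\|_1}{768}=513m+\frac X2 .
\]
The expected number of steps on $\cE$ is $O(q(m+X)\log m)$, and Lemma~\ref{lem:impl} gives the time bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Start from $y^0$ and $\mu_0:=c^Tf^0-b^Ty^0$. Since $\gap(y^0)\le\mu_0$ and $s^*\le s(y^0)$, the initial value of $X$ is at most $m+1$. Run phases, halving $\mu$ after each one, until $\mu\le m^{-6}$. There are $O(\log m)$ phases.

Let $X_k$ be the value of $X$ after $k$ phases. Let $\cG_k$ be the event that each of the first $k$ phases started from a regular state and that its event $\cE$ occurred. On $\cG_k$ all slacks are at least $128^{-k}=m^{-O(1)}$. If the current state is regular, they are also bounded above, because
\[
\tfrac12\|s\|_1\le(f^0)^Ts=c^Tf^0-c^Tf^*+\gap(y)\le m^{O(1)} .
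\]
So Lemma~\ref{lem:phase} applies to the next phase, and
\[
\E[\one_{\cG_{k+1}}X_{k+1}]\le\tfrac12\E[\one_{\cG_k}X_k]+513m .
\]
By induction, $\E[\one_{\cG_k}X_k]\le1026m$ for all $k$. By Markov's inequality and a union bound, with probability $1-O(\log m/m)$ all states, including the last, are regular and all the events $\cE$ occur. The expected time spent on this event is within the bound of the theorem.

Consider the last state in this case. If $f^*_e>0$, then $f^*_e\ge1$ and so $s_e\le\gap(y)\le m^2\mu\le m^{-4}$. If $f^*_e=0$, then $s_e\ge s^*_e/m^2>m^{-4}$. Thus the arcs of slack at most $m^{-4}$ are exactly the support of $f^*$. They form a forest, so we recover $f^*$ from the demands by repeatedly removing a leaf.

We accept the resulting flow only if it is integral and feasible and its cost is less than $b^Ty+1$. Since $s(y)\ge0$ and the optimal cost is an integer, an accepted flow is optimal. We cut a run off after ten times the above time bound. Including the event in Lemma~\ref{lem:prep}(b), a run then ends with an accepted flow with probability at least $\frac13$. We repeat with fresh randomness until this happens.
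\end{proof}

\section{An Improved $O(m\log^{4+o(1)}m\cdot\log(mU))$-Time Algorithm}\label{sec:improved}

Theorem~\ref{thm:ca} is itself a dictionary routine, so Section~\ref{sec:basic} already gives a near-linear running time. That time is dominated by the factor $\log^Cm$. In this section we remove the dependence on $C$.

\begin{theorem}\label{thm:dict}
There is a dictionary routine of quality $\log^{2+o(1)}m$ and time $O(m\log^4m)$.
\end{theorem}

\subsection{Modified Algorithm}\label{sec:modified}

We shrink the graph in a constant number of stages and apply Theorem~\ref{thm:ca} to what remains. The parameters are
\[
K:=\lceil\log_2m\rceil^2,\qquad \kappa:=\big\lceil2^{\sqrt{\log_2K}}\big\rceil,\qquad r:=\lceil8\kappa\ln K\rceil,\qquad\beta:=9r+4,
\]
\[
J:=1+\log_\kappa K,\qquad\alpha:=12\beta^2(\beta/\kappa)^J .
\]
Since $\beta/\kappa=O(\log K)$ and $J\le1+\sqrt{\log_2K}$, we have $\alpha=K^{o(1)}=\log^{o(1)}m$.

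A stage receives a connected graph $G$ with $m'\le m$ edges, whose weights $w$ are within a factor $m^{O(1)}$ of each other. It is built from the following procedure.

\paragraph{Truncated Ball Growing.}
The procedure is given multiplicities $\nu_e\ge1$ that sum to $2m'$. Give each edge the length $\ell_e:=\nu_e/w_e$. Let $L_j:=\beta^j\min_e\ell_e$, and let $j_e$ be the least $j\ge0$ with $L_j\ge\ell_e$.

We maintain a forest $F$, whose trees we call \emph{clusters}. Each cluster has a \emph{center} and is either \emph{open} or \emph{closed}. Initially all clusters are open singletons. We process the levels $j=0,1,\dots$ in turn.

An edge is \emph{unsettled} if it joins two different clusters that are not both closed. It is \emph{live} at level $j$ if it is unsettled at the start of the level and $j\ge j_e$. Its \emph{mass} is then $\nu_e\kappa^{j-j_e}$. The \emph{volume} of a cluster is the total mass of its live edges, and volumes of different clusters add. Level $j$ does the following.

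\begin{enumerate}
\item While some open cluster with a live edge is not yet in a ball, start a new \emph{ball} from it, with the same center. Call an open cluster \emph{free} if it is not yet in any ball. Expand the ball as long as its volume $\mathrm{vol}$ is less than $K$ and its live edges to free clusters have mass more than $\mathrm{vol}/(4\kappa)$. An expansion adds all those free clusters to the ball, and adds one such edge for each of them to $F$.
\item Each ball of volume at least $K$ becomes a closed cluster. The other balls are called \emph{light}.
\item Consider each light ball that has a live edge to a cluster that was closed by the end of step 2. Add one such edge to $F$, merging the ball into that cluster. The closed cluster keeps its center. The remaining light balls become open clusters.
\end{enumerate}

We stop when no edge is unsettled, and take the final centers as the roots of $F$.

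Whenever an open cluster $S$ ends a level inside a cluster with a different center, we add $S$ to a family $\cS$. We let $\pi_S$ be the path in $F$ from its old center to the new one. The \emph{load} of an edge is
\[
\lambda_e:=\frac1{w_e}\sum_{S\in\cS:\ e\in\pi_S}w(\partial S).
\]

\paragraph{Balancing the Loads.}
A stage runs this procedure for $k:=\lceil K\ln m\rceil$ rounds. It keeps a weight $\chi_e$ for each edge, initially $1$. Each round uses the multiplicities $\nu_e:=1+m'\chi_e/\|\chi\|_1$. An edge is \emph{overloaded} in the round if $\lambda_e>K$. We put $\tilde\lambda_e:=0$ for overloaded edges and $\tilde\lambda_e:=\lambda_e$ for the others, and update
\[
\chi_e\leftarrow\chi_e(1+\tilde\lambda_e/K).
\]

The stage then picks one of the rounds uniformly at random. It outputs the family $\cS$ of that round, and the partition of the vertices into the components of $F$ after the overloaded edges are deleted. We contract each part and sparsify the result with Theorem~\ref{thm:bk}. This gives the input of the next stage.

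\subsection{Analysis of the Improved Algorithm}

\begin{lemma}\label{lem:cluster}
Truncated ball growing, including the computation of the loads, takes $O(m'\log m)$ time. The forest $F$ has at most $8m'/K+1$ trees. The family $\cS$ has at most $m'+1$ sets and depth $O(\log m)$. Moreover:
\begin{enumerate}
\item[(a)] $\sum_e\nu_e\lambda_e\le2\alpha m'$;
\item[(b)] every vertex function $x$ that vanishes at the roots can be written as $\sum_{S\in\cS}z_S\one_S$ with
\[
\sum_Sw(\partial S)|z_S|\le\sum_{e=uv}\lambda_ew_e|x_u-x_v| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Radii.} We claim that at the start of level $j$ every vertex is within distance $L_j$ of its center in $F$. A ball starts with volume at least $1$, and each expansion multiplies its volume by more than $1+\frac1{4\kappa}$. So there are at most $r$ expansions. Live edges have length at most $L_j$, and thus a ball has radius at most $(3r+1)L_j$. After step 3, a closed cluster has radius at most $3(3r+1)L_j+L_j=L_{j+1}$. This proves the claim by induction. In particular, a path $\pi_S$ created at level $j$ has length at most $L_{j+1}$.

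\medskip\noindent\emph{Masses.} A settled edge stays settled. Suppose that an edge is live at level $j$ and still unsettled afterwards. By step 3, it must join two different light balls. When the earlier of them stopped growing, this edge led to a free cluster.

Let $\mathcal M_j$ be the total mass at level $j$. The volumes of all balls sum to at most $2\mathcal M_j$. So the edges just described have mass at most $\mathcal M_j/(2\kappa)$ at level $j$, and at most $\mathcal M_j/2$ at level $j+1$. Hence
\[
\mathcal M_{j+1}\le\tfrac12\mathcal M_j+\sum_{e:\,j_e=j+1}\nu_e,
\qquad\text{and so}\qquad
\sum_j\mathcal M_j\le4m' .
\]
It follows that step 2 creates at most $8m'/K$ closed clusters in total. Since $G$ is connected, in the end either all clusters are closed or there is only one cluster. This bounds the number of trees.

An edge incident to a light ball has mass less than $K$. So an edge can be live at level $j$ only if $j-j_e\le J$. As the lengths are within a factor $m^{O(1)}$ of each other, there are $O(\log m)$ levels.

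\medskip\noindent\emph{Size and time.} Each level puts a vertex into at most one set of $\cS$, which bounds the depth. Each set of $\cS$ corresponds to a vertex that stops being a center, which bounds the size. A level takes $O(m')$ time, including the computation of the weights $w(\partial S)$. The loads are obtained at the end from lowest common ancestors and subtree sums in $F$.

\medskip\noindent\emph{Proof of (a).} Since $\nu_e=w_e\ell_e$,
\[
\sum_e\nu_e\lambda_e=\sum_Sw(\partial S)\,\ell(\pi_S)=\sum_e\frac{\nu_e}{\ell_e}\sum_{S:\,e\in\partial S}\ell(\pi_S).
\]
Fix $e$, and let $j$ be the last level at whose start $e$ is unsettled. The edge $e$ leaves at most two sets created at any one level, and none created after level $j$. So the inner sum is at most $4L_{j+1}$.

We have $L_{j_e}\le\beta\ell_e$. If $j<j_e$, then $e$ contributes at most $4\beta\nu_e$. Otherwise it contributes at most $4\beta^{j-j_e+2}\nu_e$, which is at most $4\beta^2(\beta/\kappa)^J$ times its mass at level $j$. The total is at most $8\beta m'+16\beta^2(\beta/\kappa)^Jm'\le2\alpha m'$.

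\medskip\noindent\emph{Proof of (b).} Let $z_S$ be the value of $x$ at the old center of $S$ minus its value at the new center. The centers of the clusters containing a vertex $v$ start at $v$ and end at its root, and they change only when a set containing $v$ is added to $\cS$. So $\sum_{S\ni v}z_S$ telescopes to $x_v$. The bound follows from $|z_S|\le\sum_{uv\in\pi_S}|x_u-x_v|$ and the definition of the loads.
\end{proof}

\begin{lemma}\label{lem:stage}
A stage finds its family $\cS$ and its partition in $O(m'\log^4m)$ time, and the partition has $O(\alpha m'/K+1)$ parts. Every fixed $y$ can be written as $y=\sum_{S\in\cS}z_S\one_S+y'$, where $y'$ is constant on each part and
\[
\E\Big[\sum_Sw(\partial S)|z_S|\Big]\le5\alpha\|y\|_w,\qquad\E\big[\|y'\|_w\big]\le6\alpha\|y\|_w .
\]
\end{lemma}

\begin{proof}
There are $k=O(\log^3m)$ rounds, which gives the time bound. By Lemma~\ref{lem:cluster}(a) and the choice of $\nu$, every round satisfies
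\[
\sum_e\lambda_e\le2\alpha m',\qquad\sum_e\chi_e\lambda_e\le2\alpha\|\chi\|_1 .
\]
The first inequality shows that at most $2\alpha m'/K$ edges are overloaded, which bounds the number of parts. The second shows that $\|\chi\|_1\le me^{2\alpha k/K}$ at the end. On the other hand, $1+x\ge2^x$ for $0\le x\le1$. So the final value of $\chi_e$ is at least $2^{k\E[\tilde\lambda_e]/K}$, where the expectation is over the choice of the round. Taking logarithms,
\[
\E[\tilde\lambda_e]\le\frac{(K/k)\ln m+2\alpha}{\ln2}\le5\alpha\qquad\text{for every edge }e .
\]

Now consider the chosen round. Let $x$ be the function that vanishes at the roots, does not change across overloaded edges of $F$, and changes in the same way as $y$ across all other edges of $F$. Then $y':=y-x$ is constant on each part. Lemma~\ref{lem:cluster}(b) writes $x=\sum_Sz_S\one_S$ with
\[
Z:=\sum_Sw(\partial S)|z_S|\le\sum_{e=uv}\tilde\lambda_ew_e|y_u-y_v| .
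\]
Hence $\E[Z]\le5\alpha\|y\|_w$. By the triangle inequality, $\|y'\|_w\le\|y\|_w+\|x\|_w\le\|y\|_w+Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dict}]
We run stages until at most $m/\log^Cm$ edges remain, and apply Theorem~\ref{thm:ca} to the last graph. The dictionary consists of all the sets found, each pulled back through the contractions to the original vertices.

Before using Theorem~\ref{thm:bk} or~\ref{thm:ca}, we scale the weights and round them to polynomially bounded integers, which loses a constant factor. If the graph has fewer than $\sqrt m$ vertices, we also pad it with pendant edges, and afterwards discard the added vertices. Each call then fails with probability $O(1/m)$. The routine succeeds if no call fails.

A stage with $m'>m/\log^Cm$ edges leaves $O((\alpha m'/K+\sqrt m)\log m)\le m'/\sqrt{\log m}$ edges. So there are at most $2C+1$ stages. The total time is therefore $O(m\log^4m)$, the weights stay polynomially bounded, and the dictionary has $O(m)$ sets and depth $O(\log m)$.

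Suppose that the sets found after some stage have quality $q'$ for the sparsified graph produced by that stage. Decompose a fixed $y$ as in Lemma~\ref{lem:stage}. The function $y'$ is a function on the contracted graph, and it is determined before the later stages draw their random choices. Sparsification changes $\|y'\|_w$ and the weight of every cut by at most a constant factor. So together with the sets of this stage we obtain quality $O(\alpha(1+q'))$ for the input of the stage. The last graph has quality $O(q_0)$. Altogether the quality is $O(\alpha)^{2C+1}q_0=\log^{2+o(1)}m$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:maxflow} and~\ref{thm:mincost}]
Theorem~\ref{thm:mincost} follows from Theorems~\ref{thm:reduction} and~\ref{thm:dict}. It covers maximum flow with polynomially bounded capacities: give all arcs cost $0$, and add an arc from $t$ to $s$ with cost $-1$ and capacity equal to the sum of the capacities.

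For general $U$, we solve the problem with capacities $\lfloor u_e/m^j\rfloor$ for $j=\lceil\log_mU\rceil,\dots,1,0$. Multiplying a maximum flow for $j+1$ by $m$ gives a feasible flow for $j$. The previous minimum cut shows that fewer than $m^2$ further units can be sent. So we may cap the residual capacities at $m^2$ and apply Theorem~\ref{thm:mincost}. There are $O(\log(mU)/\log m)$ such calls, which gives the bound of Theorem~\ref{thm:maxflow}.

The vertices reachable from $s$ in the final residual graph form a minimum cut. Bipartite $b$-matching is a maximum flow problem with $O(m)$ arcs and capacities at most $B$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:prep}}\label{app:prep}

Remove loops, saturating those of negative cost. Remove arcs of capacity zero and isolated vertices. Let $n$ be the number of vertices and $C_0$ the largest absolute value of a cost. For each arc add a reverse arc with the same capacity and cost $nC_0+1$. Join the connected components by pairs of opposite arcs of capacity $1$ and that same cost. A simple cycle through a new arc has positive cost, so optimal circulations avoid the new arcs. Filling every arc to half its capacity now gives a circulation.

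Let $m_1$ be the number of arcs and $U$ the largest capacity. Replace each cost $c_a$ by $(2m_1^2U^2+1)c_a+r_a$, where the $r_a$ are independent and uniform in $\{1,\dots,2m_1U\}$. The terms $r_a$ contribute between $0$ and $2m_1^2U^2$ to the cost of any circulation. So an integral optimum for the new costs is optimal for the old ones.

Fix all costs except that of $a$. The optimal value is a concave piecewise linear function of the cost of $a$, with integer slopes in $[0,U]$. It therefore has at most $U$ breakpoints. Two optimal circulations can differ on $a$ only at a breakpoint. By a union bound, the optimum is unique with probability at least $\frac12$.

Replace each arc $a=(u,v)$ of capacity $u_a$ by a new vertex $x_a$ of demand $u_a$, an arc $(u,x_a)$ with the cost of $a$, and an arc $(v,x_a)$ of cost $0$. Give each old vertex a demand of minus the total capacity entering it. A circulation with value $g_a$ on $a$ corresponds to the feasible flow with values $g_a$ and $u_a-g_a$ on the two new arcs. This is a cost-preserving bijection, which proves (a). The half-capacity circulation gives $f^0$.

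Suppose that the optimum $f^*$ is unique. It is then a vertex of the feasible region, so it is integral and supported on a forest. Consider the residual graph, which contains all arcs and the reverses of the support arcs. By uniqueness, every simple cycle in it that uses an arc outside the support has cost at least $1$. So no negative cycle appears if we subtract $1/|V|$ from the cost of each such arc.

Let $y^*_v$ be the least cost of a path ending at $v$ under these modified costs, the empty path included. Then $s^*_e=0$ on the support and $s^*_e\ge1/|V|$ elsewhere, so $y^*$ is optimal. If $C_1$ is the largest absolute value of a perturbed cost, then $|y^*_v|\le|V|(C_1+1)$. Let $y^0$ be $0$ on the old vertices and $-4|V|(C_1+1)$ on the vertices $x_a$. Every slack of $y^0$ is at least $C_1+2|V|(C_1+1)\ge\max_es^*_e$. This proves (b).

\subsection{Proof of Fact~\ref{fa:xi}}\label{app:fact}

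For $\omega\in[j,j+1)$ with $j\ge0$ we have $2^j\le1+\xi(\omega)<2^{j+1}=\hat\xi(\omega)$. For $\omega<0$ we have $\xi(\omega)=0$ and $\hat\xi(\omega)=2$. This gives the first two inequalities of (a). If $\omega\le1$ then $\xi(\omega)\le1$, and if $\omega\ge1$ then $\xi(\omega)=2\xi(\omega-1)+1\le2\Psi(\omega)+1$. This gives the third.

The first part of (b) is immediate. The second holds because the slope of $\xi$ on $[\omega-1,\omega+1]$ is at most $\hat\xi(\omega)$.

For (c), the left-hand side is minimized at a point $\omega_0\ge0$ with $\xi(\omega_0)=2a$, and we may take $\omega_0\le1+\log_2(1+2a)$. Now use $\Psi\ge0$.

\subsection{Proof of Lemma~\ref{lem:impl}}\label{app:impl}

We compute $M$, $g$, and the prefix sums of $|M_{ei}|$ along each column from the lists of the dictionary in $O(m\log m)$ time.

\paragraph{Lazy Dual Steps.}
The speed $v_i$ changes only when an arc $e$ with $M_{ei}\ne0$ is picked. Between such moments $\omega_i$ is an affine function of the clock, and we store this function. We call $\max\{0,\lfloor\omega_i\rfloor\}$ together with the sign of $\omega_i$ the \emph{piece} of $i$. As long as the piece does not change, $\hat z_i$ is constant and $z_i$ is also an affine function of the clock.

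All step lengths are powers of two larger than $1/(4m^7)$, so the clock stays on a grid with $m^{O(1)}$ points. For each $i$ we keep in a priority queue the first grid point at which its piece will change. The keys are integers of $O(\log m)$ bits, so each operation takes $O(\log\log m)$ expected amortized time \cite{Willard83}. A dual step advances the clock and processes the changes that have become due.

Between two changes of $v_i$, the number of piece changes is at most one plus the distance travelled by $\omega_i$. By \eqref{eq:speed}, a dual step moves $\omega$ by at most $d$ in $\ell_1$-norm. A primal step touches at most $d$ coordinates. So there are $O(D+dN)$ queue operations in total.

\paragraph{Averages.}
We maintain the global sum $\sum ht$, along with $t=\sum h$. The contribution of coordinate $i$ to $\sum hz_i$ over a stretch of steps in which $z_i$ is affine in $t$ is a linear combination of the increments of these two sums. We add it in constant time when the stretch ends.

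\paragraph{Sampling.}
The rates $\rho_e$ are sums of three terms, and we know the total of each. We first choose one of the three terms, or no arc, with the appropriate probabilities. For the term $\eta f_e$ we sample from a balanced binary tree of partial sums. For the constant term we sample uniformly. For the last term we pick $i$ with probability proportional to $\hat z_i$, and then $e$ with probability $|M_{ei}|$ by binary search.

The values $\hat z_i$ are powers of two of size $m^{O(1)}$. We keep the coordinates in $O(\log m)$ arrays, one for each value, so a change takes constant time and a sample takes $O(\log m)$ time. Once $e$ is picked, we compute $p_e$ and $\rho_e$ and perform \eqref{eq:update} by visiting the at most $d$ entries of its row.

\subsection{Remark on Finite Precision}\label{app:precision}

Our theorems are stated for exact arithmetic. We indicate why numbers of $O(\log m)$ bits are enough for Theorem~\ref{thm:mincost}, without spelling out each rounding.

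A phase has at most $m^8$ steps, and all its quantities have magnitude $m^{O(1)}$. Store them to absolute precision $m^{-c}$ for a large constant $c$. Round $f_e$ upward, and evaluate $\tau$ and $\hat z$ on the stored values. Lemma~\ref{lem:drift} holds from every state, so rounding adds only $m^{O(1)-c}$ to each of its bounds. It likewise changes the expected factor for $e^{P_e}/f_e$ by at most $m^{O(1)-c}$. These errors are negligible even when summed over all steps. In Section~\ref{sec:improved}, all bounds tolerate relative errors of size $m^{-c}$, so floating point numbers with mantissas of $O(\log m)$ bits suffice.

\end{document}
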